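\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem*{remarks}{Remarks}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Bd}{\partial}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Algebraic hypersurfaces and ribbon submanifolds of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{INTRODUCTION}

Let $f\in\C[z_1,\dots,z_n]$, let $B\subset\C^n$ be the closed unit ball, and let $S=\Bd B$. Call $f$ \emph{regular} if $0$ is a regular value both of $f|B$ and of $f|S$. Then $V_f=B\cap f^{-1}(0)$ is a compact oriented submanifold of real codimension $2$, and its boundary $K_f$ is a knot or link in $S$. Up to smooth isotopy of $B$, which submanifolds are obtained in this way?

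For $n=2$ the subject belongs to braid theory. Rudolph \cite{R83} showed that every quasipositive link is a $K_f$, and Boileau and Orevkov \cite{BO} proved the converse. For $n\ge3$ the classical examples are the links of isolated singularities. Rudolph \cite{R15} began a wider study, and found many $3$-manifolds cut out by complex surfaces on strictly pseudoconvex $5$-spheres. As far as we know, no characterization has been given for any $n\ge3$. We give one for every $n\ge4$.

Theorems of Eliashberg \cite{E,CE}, and of Forstneri\v c and Slapar \cite{FS}, produce complex-analytic objects from topological data in great variety. In those theorems the domain, or its complex structure, is built along with the object, by adding thin handles. Here the domain is given in advance. A function built on a thin handlebody may be approximated by a polynomial, but the polynomial will have further zeros in $B$ about which nothing is known. We shall therefore add handles to the hypersurface while the domain stays fixed.

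Roundness plays no part in the argument. A \emph{Stein domain} is a compact regular sublevel set $W=\{\rho\le0\}$ of a smooth strictly plurisubharmonic exhaustion of a Stein manifold of dimension $n$. Write $A^\infty(W)$ for the functions smooth on $W$ and holomorphic inside. For these, regularity, $V_f$ and $K_f$ are defined as above. A \emph{Stein ball} is a Stein domain diffeomorphic to $B$; we identify the two as oriented smooth manifolds.

Let $F\subset B$ be a compact oriented smooth submanifold of codimension $2$, transverse to $S$, with boundary $K=F\cap S$. We call $F$ a \emph{Lefschetz submanifold} if
\[
(F,K)\ \text{is $(n-2)$-connected}\quad\text{and}\quad (B-F,\,S-K)\ \text{is $(n-1)$-connected}.
\]
We call $F$ \emph{ribbon} if, after an isotopy, $F$ misses the origin and $|z|^2$ restricts to a Morse function on $F$ with all indices at most $n-1$.

In \S2 we collect the embedded Morse theory that is needed, and recall why each $V_f$ is a Lefschetz submanifold. In \S3 we trade handles to show that Lefschetz submanifolds are ribbon. The analytic step is in \S4. If $w$ is a suitable function vanishing along an isotropic disk in $\Bd W$, then the hypersurface $f\cdot(w+\e/2)=\e$ is $V_f$ with exactly one handle added, and the disk is the core of that handle. In \S5 an $h$-principle makes every core isotropic, and the following theorem results.

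\begin{theorem*}
Let $n\ge4$, and let $W$ be any Stein ball of dimension $n$. These conditions on $F$ are equivalent:
\begin{enumerate}
\item[(a)] $F$ is isotopic, with its orientation, to $V_f$ for some regular $f\in A^\infty(W)$;
\item[(b)] $F$ is a Lefschetz submanifold;
\item[(c)] $F$ is ribbon.
\end{enumerate}
When $W$ is the unit ball of $\C^n$, the function $f$ may be taken to be a polynomial.
\end{theorem*}

In particular, for $n\ge4$, every embedding type that occurs in some Stein ball already occurs algebraically in the round one. Every simple knot is a $K_f$, so every concordance class of knots contains one. Every group of a knot in $S$ is the group of a $K_f$ for which $V_f$ is diffeomorphic to a ball. On the other hand, for even $n$ we exhibit slice knots that are not of the form $K_f$. These examples are worked out at the end of \S5, where we also show that the theorem is false for $n=2$ and $n=3$.

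\section{FRAMED DISKS AND EMBEDDED HANDLES}

For embedded Morse theory we refer to Perron \cite{P} and to Borodzik and Powell \cite{BP}. By a theorem of Cerf \cite{C}, every orientation-preserving diffeomorphism of a ball of dimension at least $6$ is isotopic to the identity. So we may replace isotopy of $F$ by oriented diffeomorphism of the pair $(B,F)$.

Let $Y$ be a closed oriented $(2n-1)$-manifold, and $K\subset Y$ a closed oriented submanifold of codimension $2$. A \emph{$k$-disk on $K$} is a smooth map $\Delta\colon D^k\to Y$ with $\Delta^{-1}(K)=\Bd D^k$, whose inward derivative $e$ along $\Bd D^k$ is nowhere tangent to $K$. Homotopies and isotopies are through such maps. Up to homotopy, a disk on $K$ is a map of $(D^k,\Bd D^k)$ into the exterior of $K$ and its boundary.

A \emph{framing} of an embedded disk on $K$ is a nowhere zero field $\theta$ of covectors of $Y$ along $\Delta$ which annihilates $T\Delta$, and which along $\Bd\Delta$ annihilates $TK$. We also require that $\theta(e')>0$ along $\Bd\Delta$ whenever $(e,e')$ is a positive basis of the normal plane of $K$. For $k\ge2$ this only fixes the sign of $\theta$. For $k=1$ it says that the handle described below respects orientations.

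Let $T\subset Y\times[a,b]$ be an oriented cobordism of codimension $2$, with levels $K_t$, on which the height $t$ has a single critical point $(p,c)$, nondegenerate of index $k$. Near that point $T$ is the graph of a Morse function $h$ on a real hypersurface $H\subset Y$. Take a $k$-manifold $\Lambda\subset H$ on which $h$ has a nondegenerate maximum at $p$. For $t$ slightly less than $c$, the set $\Lambda\cap\{h\ge t\}$ is a disk on $K_t$, framed by the conormal of $H$. Follow it back along the isotopy of the levels to a framed disk on $K_a$. This is the \emph{core} of $T$. By the Morse lemma and uniqueness of tubular neighborhoods, \emph{the isotopy class of the framed core determines $T$ up to a diffeomorphism of $Y\times[a,b]$ fixed on $Y\times\{a\}$.} Adjoining $T$ is called \emph{attaching a handle} along the core. It adds a $(k+1)$-handle to the complement.

When there are several critical points, choose a gradient-like vector field on $Y\times[a,b]$ that is tangent to $T$ and vanishes only at the critical points \cite[\S3]{BP}. A critical point of index $k$ then has a \emph{descending membrane} of dimension $k+1$ and an \emph{ascending membrane} of dimension $2n-1-k$. Their edges are its descending and ascending manifolds in $T$. They cut nearby levels in the core and in the \emph{cocore}, a disk of dimension $2n-2-k$. We shall use three operations; the first two are the rearrangement and cancellation theorems of \cite{BP}.

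\emph{Rearrangement.} The critical points can be put in order of increasing index, with those of equal index in any order. A critical point can be lowered past others whose cocores are disjoint from its core.

\emph{Cancellation.} Let two consecutive critical points have indices $k$ and $k+1$. Suppose the cocore of the first meets the core of the second in just one point, and that this is a transverse intersection of their boundaries in $K_t$. Then both critical points can be removed.

\emph{Birth.} A cancelling pair of indices $k$, $k+1$ can be created near any noncritical point of $T$. The core of the first is then a small null-homotopic disk.

The necessity of the Lefschetz conditions is the argument of Andreotti and Frankel \cite{AF}.

\begin{lemma}\label{nec}
If $f$ is regular on a Stein ball $W$, then $V_f$ is a Lefschetz submanifold, and $W-V_f$ has the homotopy type of an $n$-complex.
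\end{lemma}

\begin{proof}
Perturb $\rho$ inside $W$ so that it is Morse on $W$ and on $V_f$, and so that no critical point of $\rho$ lies on $V_f$. By strict plurisubharmonicity the indices are at most $n$ on $W$ and at most $n-1$ on $V_f$. So the complement is built from handles of index at most $n$. Now use $-\rho$. It builds $V_f$ from $K_f$ with handles of index at least $n-1$, and it builds $W-V_f$ from $\Bd W-K_f$ with handles of index at least $n$.
\end{proof}

\section{LEFSCHETZ SUBMANIFOLDS ARE RIBBON}

In this section $n\ge4$. The proof adapts the handle trading of the $h$-cobordism theorem to embedded handles.

\begin{lemma}\label{trade}
Every Lefschetz submanifold $F$ is ribbon.
\end{lemma}

\begin{proof}
Delete a small central ball disjoint from $F$. Regard what is left as $S\times[0,1]$, with the height $t$ increasing \emph{inward}, so that $K$ lies in the bottom level. Make $t$ Morse on $F$, with the critical points in order of index. We must remove all critical points of index at most $n-2$. Let $i\le n-2$ be the least index present, and let $p$ be the last critical point of index $i$. It is enough to exchange $p$ for a critical point of index $i+2$.

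Let $L$ be a level just above $p$, and $C\subset L$ the cocore of $p$. Let $L'$ be a level above the points of index $i+1$ and below those of greater index. By a \emph{half-disk} we mean a map of half of a Euclidean ball which sends exactly the round face to $F$, with inward derivative there not tangent to $F$, and which sends the flat face into a level. Thus the flat face is a disk in the sense of \S2, and the half-disk is a null-homotopy of it. General position will always be applied twice: to the round face in $F$, and to the rest in the complement of $F$.

\emph{First we find an $(i+1)$-disk in $L$ that meets $C$ once and is null-homotopic in $(S\times[0,1],F)$.} Take Morse coordinates $(x,u)\in\R^i\times\R^{2n-2-i}$ on the hypersurface $H$ at $p$. In them $F\cap L$ is $\{|u|^2-|x|^2=c\}$ for some small $c>0$, and $C=\{x=0,\ |u|^2\le c\}$. For a unit vector $u_0$, the set
\[
\delta=\{(x,su_0):\ \sqrt{c+|x|^2}\le s\le\sqrt{2c}\}
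\]
is a half-disk of dimension $i+1$ in $L$. It meets $C$ in one point, at which its round face is transverse to $\Bd C$. Its flat face $\gamma$ misses all the cocores, so it flows down to an $i$-disk $\gamma_0$ on $K$. Together with the track of $\gamma$, the half-disk $\delta$ forms a half-disk with flat face $\gamma_0$.

This half-disk can be deformed, keeping $\gamma_0$ fixed, to a half-disk $\delta_0$ in the bottom level. Indeed, its round face is an $i$-cell in the normal circle bundle of $F$, and can be pushed over $K$ because $(F,K)$ is $(n-2)$-connected. The rest is then an $(i+1)$-cell in $(B-F,S-K)$, which is $(n-1)$-connected. In general position $\delta_0$ misses the cores of the points of index $i$, since $2i+1<2n-1$ and $2i-1<2n-3$. So it flows up to a half-disk $\delta_1\subset L$ with flat face $\gamma$, disjoint from $C$. Put $\Delta=\delta\cup\delta_1$. By construction $\delta$ and $\delta_1$ are homotopic relative to $\gamma$ in $(S\times[0,1],F)$, so $\Delta$ is null-homotopic there. As $i+1\le n-1$, a perturbation makes $\Delta$ embedded and disjoint from the cores of the points of index $i+1$.

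\emph{Next we replace $\Delta$ by a homotopic disk that becomes null-homotopic in $L'$.} Let $D$ be a half-disk of dimension $i+2$ with flat face $\Delta$. Since $2i+3<2n$ and $2i+1<2n-2$, in general position $D$ misses the descending membranes of index $i$. It also misses the ascending membranes of index at least $i+2$. So the flow pushes $D$ into the region between $L$ and $L'$.

There, in general position, $D$ meets the ascending membranes of index $i+1$ in a finite set $A$, and the descending membranes of index $i+1$ in a finite set $A'$. These sets are disjoint from each other and from the flat face. Moreover $A'$ is empty unless $i=n-2$, in which case the round face has dimension at least $3$. So we can cut the domain of $D$ along a disk parallel to the flat face, with $A'$ on the flat side of the cut and $A$ on the other. The flat side flows down into $L$, and the other side flows up into $L'$. The cutting disk does both. It therefore gives a disk $\Delta_1$ in $L$, homotopic to $\Delta$ and missing the cores, whose image $\Delta_1'$ in $L'$ is null-homotopic. We may take it to be embedded.

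\emph{Finally we turn the homotopies into isotopies.} A generic homotopy of embedded $(i+1)$-disks in a level is an isotopy if $i<n-2$. If $i=n-2$, there are finitely many moments at which the interior crosses itself or the boundary crosses itself. Omitting these crossings, we get an isotopy to a disk that differs from the intended one by finger moves along arcs. Each arc lies either in $F$ or in its complement. By general position, the arcs and their fingers can be kept off any given disks of dimension at most $n$. (The boundary of such a disk has codimension at least $n-2\ge2$ in the level of $F$.) When $i=n-2$, this applies to $C$ and to the cocores of index $i+1$.

Create a pair of critical points of indices $i+1$ and $i+2$ just above $L'$, near the point to which $\Delta_1'$ contracts. Call the first one $q$. Its core is homotopic to $\Delta_1'$, so it is isotopic to $\Delta_1'$ with fingers that miss the cocores. Hence $q$ can be lowered to just above $L$. Its core there is $\Delta_1$ with fingers, which is homotopic to $\Delta$. So the core is isotopic to $\Delta$ with fingers that miss $C$. Now $p$ and $q$ cancel, and only the new point of index $i+2$ remains.
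\end{proof}

\section{HOLOMORPHIC HANDLES ALONG ISOTROPIC DISKS}

In this section $W=\{\rho\le0\}$ is any Stein domain of dimension $n\ge2$, and $f\in A^\infty(W)$ is regular. The boundary $Y=\Bd W$ has the contact form $\alpha=\Im\Bd\rho$, whose kernel $\xi$ is the field of complex tangent hyperplanes. A submanifold tangent to $\xi$ is \emph{isotropic}. A complex linear form maps $TY$ onto $\C$ exactly when it does not vanish on $\xi$. In particular $df|\xi\ne0$ along $K_f$, and $K_f$ is a contact submanifold.

Call a framed disk $(\Delta,\theta)$ on $K_f$ \emph{isotropic} if $\Delta$ extends to a slightly larger embedded isotropic disk and $\theta$ is nowhere a positive multiple of $\alpha$. The covectors that annihilate $T\Delta$ and lie off the closed ray through $\alpha$ form a contractible set. So the last condition determines $\theta$ up to homotopy.

Fix such a disk, of dimension $k$. Parametrize the larger disk as $\Lambda=\{x\in\R^k:|x|\le3\}$, so that $\Delta=\{|x|\le1\}$ and $\Lambda\cap K_f=\Bd\Delta$. Put $P=\{|x|\le2\}$, and let $o$ be the center. We shall attach a handle to $V_f$ along $(\Delta,\theta)$. (Ambient handles of this kind are studied in the contact category by Avdek \cite{A}.)

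A smooth function is \emph{almost holomorphic} if its $\db$ vanishes to infinite order on $\Lambda$. Since $\Lambda$ is totally real, every complex linear $1$-jet along $\Lambda$ is the $1$-jet of such a function \cite{HW}. So there are almost holomorphic coordinates
\[
(\zeta,\beta,\omega)\in\C^k\times\C^{n-1-k}\times\C,\qquad \zeta=x+iy,
\]
in which $\Lambda=\{y=0,\ \beta=0,\ \omega=0\}$. We choose them so that, along $\Lambda$, we have $\Bd\rho=-d\omega$, and the $\Bd/\Bd\beta_l$ are a unitary frame, for the Levi form, of the orthogonal complement in $\xi$ of the complex span of $T\Lambda$. Write $\eta=(y,\beta)$.

Expand $\rho$ in $(\eta,\omega)$. The first derivatives of $\rho$ are constant along $\Lambda$, so the Levi form determines the terms in $y_jy_m$, in $y_j\beta_l$ and in $\beta_l\bar\beta_m$. The terms in $\beta_l\beta_m$ can be absorbed into $\omega$. We obtain
\begin{equation}\label{rho}
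\rho=-2\Re\omega+2\,y\cdot Gy+|\beta|^2+O(|\eta|^3+|\eta||\omega|+|\omega|^2),
\end{equation}
where $G=G(x)$ is real, symmetric and positive definite. The error is a Taylor remainder and may be differentiated. Replacing $\omega$ by $\omega-M\omega^2$, with $M$ large, preserves \eqref{rho} and gives also
\begin{equation}\label{pos}
\Re\omega\ge c\,(|\eta|^2+|\omega|^2)\quad\text{on $W$ near $\Lambda$, for some $c>0$.}
\end{equation}

The next lemma follows the construction of peak and interpolating functions by Hakim and Sibony \cite{HS} and by Chaumat and Chollet \cite{CC}. It uses Kohn's theorem \cite{FK}: a $\db$-closed $(0,1)$-form that is smooth on $W$ is $\db$ of a function that is smooth on $W$.

\begin{lemma}\label{peak}
There is $w\in A^\infty(W)$ with $w=0$ on $P$ and $\Re w>0$ on $W-P$, such that near $\Delta$ the difference $w-\omega$ is $\omega^2$ times a smooth function. After multiplying $f$ by a nowhere zero function in $A^\infty(W)$, we have $f=1-|x|^2$ on $P$, and $df|\xi=0$ at $o$.
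\end{lemma}

\begin{proof}
Let $\sigma(x)\ge0$ be smooth and vanish exactly on $P$. Extend it to an almost holomorphic function $\sigma(\zeta)$ that is zero for $|x|\le2$. Then $\Re\sigma(\zeta)=\sigma(x)+O(|y|^2)$. For small $a>0$, by \eqref{pos}, the function $w_0=\omega+a\sigma(\zeta)$ satisfies
\[
\Re w_0\ge\tfrac c2(|\eta|^2+|\omega|^2)+a\sigma(x)
\]
on $W$ near $\Lambda$. Let $\chi\ge0$ be a cutoff function supported in that region and equal to $1$ near $P$. As $\db w_0$ is flat on $\Lambda$, the form $\db(\chi/w_0)$ extends smoothly across $P$. Write it as $\db b$, and subtract a constant from $b$ to make $\Re b<0$. Put $w=(\chi/w_0-b)^{-1}$. Near $P$ this equals $w_0/(1-bw_0)$, so $w$ has the stated properties.

Let $q=1-\sum\zeta_j^2$. On $\Lambda$ the quotient $f/q$ is smooth and nowhere zero. Choose a smooth function $h_0$ on $W$, almost holomorphic near $P$, with $e^{h_0}=f/q$ on $P$ and on a whole neighborhood of $o$. The form $(\db h_0)/w$ is smooth and $\db$-closed, so it equals $\db b'$ for a smooth $b'$. Then $h=h_0-wb'$ lies in $A^\infty(W)$. The function $e^{-h}f$ equals $q$ on $P$ and $qe^{wb'}$ near $o$. Both $dq$ and $dw$ vanish on $\xi$ at $o$.
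\end{proof}

With $f$ so normalized, put
\[
\Phi_\tau=f\cdot(w+\tau)-\e,\qquad Z_\tau=\{\Phi_\tau=0\}.
\]

\begin{lemma}\label{reg}
Let $\e>0$ be small enough. Then for all $\tau\in(0,1]$ we have $d\Phi_\tau\ne0$ on $Z_\tau$. Also $d\Phi_\tau|\xi\ne0$ on $Z_\tau\cap Y$, except at the point $o$ when $\tau=\e$.
\end{lemma}

\begin{proof}
Take a sequence $\e\to0$, with values of $\tau$ and points $z\in Z_\tau$ at which either $d\Phi_\tau=0$, or $z\in Y$ and $d\Phi_\tau|\xi=0$. We may suppose $(z,\tau)\to(z_*,\tau_*)$. It suffices to show that eventually $d\Phi_\tau\ne0$ and $z=o$, for then $\tau=\e$.

If $w(z_*)+\tau_*\ne0$, the functions $f-\e/(w+\tau)$ converge to $f$ in $C^1$ near $z_*$, and this contradicts regularity. So $\tau_*=0$ and $z_*\in P$. At $z$ we have $f=\e/(w+\tau)$, so
\begin{equation}\label{ref}
\Re f>0.
\end{equation}
Hence $z_*\in\Delta$. Put $\mu=\e/f(z)^2$, so that $d\Phi_\tau=f\,(dw+\mu\,df)$ at $z$. If $f(z_*)\ne0$, then $\mu\to0$ while $dw\ne0$ at $z_*$. If $f(z_*)=0$, then $dw$ and $df$ are independent at $z_*$, because only the first vanishes on $\xi$. In both cases $d\Phi_\tau\neq0$ eventually. So $z\in Y$, and $dw=-\mu\,df$ on $\xi$.

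Up to terms flat on $\Lambda$, the complex bundle $\xi$ is spanned by
\[
X_j=\frac{\Bd}{\Bd\zeta_j}-\frac{\rho_{\zeta_j}}{\rho_\omega}\frac{\Bd}{\Bd\omega},\qquad
X'_l=\frac{\Bd}{\Bd\beta_l}-\frac{\rho_{\beta_l}}{\rho_\omega}\frac{\Bd}{\Bd\omega}.
\]
By \eqref{rho}, $X_jw=-2i(Gy)_j$ and $X'_lw=\bar\beta_l$, with errors $O(|\eta|^2+|w|)$. So the coordinates of $z$ satisfy
\begin{equation}\label{tang}
2i(Gy)_j=\mu X_jf+O(|\eta|^2+|w|),\qquad
\bar\beta_l=-\mu X'_lf+O(|\eta|^2+|w|).
\end{equation}
On $Y$, \eqref{rho} gives $|w|=O(|\Im w|+|\eta|^2)$. Also $\Im w=\Im(\e/f)=-|\mu|\Im f$ at $z$. Thus
\begin{equation}\label{w}
|w|=O(|\mu|\,|\Im f|+|\eta|^2).
\end{equation}
Since $\eta\to0$ and $\Im f\to0$, it follows from \eqref{tang} and \eqref{w} that $|\eta|=O(|\mu|)$ and $|\eta|^2+|w|=o(|\mu|)$.

Suppose that $z_*$ has coordinate $x_*\ne0$. At $z_*$ we have $X_jf=-2x_{*j}$; write $b_l$ for $X'_lf(z_*)$. Pass to a subsequence along which $\mu/|\mu|\to u$. By \eqref{tang},
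\[
y/|\mu|\to iu\,G^{-1}x_*,\qquad \beta_l/|\mu|\to-\bar u\,\bar b_l .
\]
As $y$ is real, $u=im$ with $m=\pm1$. Now $f$ is real on $P$, and its Taylor expansion from $P$ gives
\[
\Im f=-2x_*\cdot y+\Im\sum b_l\beta_l+o(|\mu|)
=m|\mu|\Bigl(2x_*\cdot G^{-1}x_*+\sum|b_l|^2+o(1)\Bigr).
\]
So $\Im f$ and $\Im\mu$ eventually both have the sign of $m$. But $\Im\mu=-2\e\,\Re f\,\Im f/|f|^4$, so by \eqref{ref} their signs are opposite. This contradiction shows that $z_*=o$.

Now $\mu=\e(1+o(1))$. By Lemma \ref{peak},
\[
X_jf=-2x_j+O(|\eta|+|w|),\quad X'_lf=O(|x|+|\eta|+|w|),\quad \Im f=O(|\eta|+|w|).
\]
From \eqref{w} we get $|w|=O(\e|\eta|+|\eta|^2)$. From \eqref{tang} we then get $|\eta|=O(\e|x|)$, so that $|\eta|^2+|w|=O(\e^2|x|)$. The real part of the first equation in \eqref{tang} becomes
\[
0=-2\e(1+o(1))\,x+O(\e^2|x|).
\]
So eventually $x=0$. Then $\eta=0$ and $w=0$, that is, $z=o$.
\end{proof}

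\begin{lemma}\label{handle}
For small $\e$ the function $g=\Phi_{\e/2}$ is regular, and $(W,V_g)$ is diffeomorphic to $(W,V_f)$ with a handle attached along $(\Delta,\theta)$.
\end{lemma}

\begin{proof}
At $o$ we have $df=\kappa\,d\omega$ for some $\kappa\in\C$. Fix $\tau_0\in(0,1]$ with $\tau_0|\kappa|<1$, and take $\e$ much smaller than $\tau_0$. Letting $\e$ decrease to $0$ in the equation of $Z_{\tau_0}$ gives an isotopy from $Z_{\tau_0}$ to $V_f$. Consider
\[
T=\{(z,\tau):\ z\in Z_\tau\cap Y,\ \e/2\le\tau\le\tau_0\},
\]
with height $-\tau$. By Lemma \ref{reg}, $g$ is regular, and away from $(o,\e)$ the set $T$ is a manifold on which the height has no critical points.

Near $(o,\e)$ put $\Psi=\e/f-w$. Then $T$ is the graph of $\tau=\Psi$ over $H=Y\cap\{\Im\Psi=0\}$. Near $o$ this set is a smooth hypersurface that contains $\Lambda$, is tangent to $\xi$ at $o$, and has coordinates $(x,\eta)$. On $\Lambda$ the function $\Psi=\e/(1-|x|^2)$ has a nondegenerate minimum. As $\e\to0$, the quadratic part of $\Psi|H$ at $o$ tends to $-y\cdot Gy-|\beta|^2/2$, by \eqref{rho}. So it is negative definite on the $\eta$-plane. Hence the height has a nondegenerate critical point of index $k$.

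Next choose a $\tau$-dependent vector field $v$ on $W$ that points strictly inward along $Y$ and satisfies $d\Phi_\tau(v)=f$ on $Z_\tau$. Both conditions are convex, so it is enough to meet them locally. This is clearly possible except at $(o,\e)$. There the equation reads $(1+\e\kappa)\,d\omega(v)=1$, so every solution has $d\rho(v)<0$. As $\tau$ decreases, the flow of $v$ preserves the family $Z_\tau$ and its complement. It embeds $(W,Z_{\tau_0})$ in $(W,Z_{\e/2})$. The rest of $W$ is a collar swept out by the points that enter through $Y$, and in this collar $Z_{\e/2}$ appears as $T$. So $V_g$ is $Z_{\tau_0}$ with $T$ adjoined.

It remains to find the core of $T$. On $P$ we have $\Phi_\tau=\tau(1-|x|^2)-\e$. So for $\tau>\e$,
\[
\Delta_\tau=\{x\in\Lambda:\ 1-|x|^2\ge\e/\tau\}
\]
is a disk on $Z_\tau\cap Y$. For $\tau$ near $\e$ it is the disk in the definition of the core. Along $\Delta_\tau$ put
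\[
\theta_\tau=d\Im\Phi_\tau|TY=-f\alpha+\tau\,d\Im f .
\]
This annihilates $T\Lambda$, and along $\Bd\Delta_\tau$ it annihilates the tangent space of $Z_\tau\cap Y$. Let $J$ be the complex structure and $e=-\sum x_j\,\Bd/\Bd x_j$. Then $\alpha(Je)=0$ and $\theta_\tau(Je)=2\tau|x|^2$. At $o$ we have $\theta_\tau=-(1+\tau\Re\kappa)\alpha$. Thus $\theta_\tau$ is a framing, and it is nowhere a positive multiple of $\alpha$. For $\tau$ near $\e$ it is close to a conormal of $H$, so these two framings are homotopic.

The core is therefore $(\Delta_{\tau_0},\theta_{\tau_0})$. Under the isotopy from $Z_{\tau_0}$ to $V_f$ it becomes $\Delta$, framed by $-f\alpha+\tau_0\,d\Im f$. This framing is homotopic to $\theta$.
\end{proof}

\section{RIBBON SUBMANIFOLDS ARE COMPLEX HYPERSURFACES}

From now on $n\ge4$. A \emph{formal isotropic embedding} of a compact manifold $M$ in a contact manifold is an embedding $\varphi$ together with a homotopy of injective bundle maps over $\varphi$, from $d\varphi$ to a map whose images are isotropic subspaces of the contact hyperplanes. An isotropic embedding counts as one, with the constant homotopy.

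We use the following $h$-principle of Gromov and Eliashberg; see \cite[Chapter 7]{CE} and \cite{M}. \emph{In a contact manifold of dimension at least $5$, a formal isotropic embedding whose homotopy is constant near $\Bd M$ can be deformed to an isotropic embedding, through formal isotropic embeddings that are fixed near $\Bd M$.} (The usual proof for closed $M$ combines the $h$-principle for isotropic immersions, a stabilization in a Darboux ball, and the Whitney trick. Each step can be done relative to a neighborhood of $\Bd M$.)

\begin{lemma}\label{iso}
Every framed disk $(\Delta,\theta)$ on $K=K_f$ of dimension $k\le n-1$ is isotopic to an isotropic framed disk.
\end{lemma}

\begin{proof}
This is clear for $k=0$, so let $k\ge1$. We may assume that the inward derivative $e$ lies in the symplectic complement $\nu$ of $\xi\cap TK$ in $\xi$.

Let $\mathcal F$ be the bundle over $D^k$ of pairs $(A,\vartheta)$, where $A\colon TD^k\to TY$ is injective and $\vartheta\ne0$ is a covector annihilating its image. Let $\mathcal I\subset\mathcal F$ consist of the pairs in which $A$ is isotropic and $\vartheta$ is not a positive multiple of $\alpha$. Over $\Bd D^k$, let $\mathcal F_K$ be the bundle of injective maps $A'\colon T\Bd D^k\to TK$, and let $\mathcal I_K$ consist of the isotropic ones. The map $A'\mapsto(A'\oplus e,\theta)$ embeds $\mathcal F_K$ in $\mathcal F$ and $\mathcal I_K$ in $\mathcal I$. On fibers, up to homotopy, these are the inclusions of Stiefel manifolds
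\[
V_{k-1}(\R^{2n-3})\to V_{k+1}(\R^{2n-1}),\qquad V_{k-1}(\C^{n-2})\to V_k(\C^{n-1}).
\]
They are fiber inclusions of bundles over $V_2(\R^{2n-1})$ and $S^{2n-3}$. So both are $(2n-4)$-connected, and $k\le2n-4$.

Since $D^k$ is contractible, there is a homotopy $s_t$ from the section $s_0=(d\Delta,\theta)$ of $\mathcal F$ to a section $s_1$ of $\mathcal I$. By the connectivity just noted, we may arrange first that $s_1|\Bd D^k$ lies in $\mathcal I_K$, and then that every $s_t|\Bd D^k$ lies in $\mathcal F_K$. This makes $\Bd\Delta$ a formal isotropic embedding in $K$, which has dimension $2n-3\ge5$. Apply the $h$-principle in $K$. Extend the resulting isotopy to $(Y,K)$, preserving $\nu$, and carry along the framed disk and the homotopy $s_t$. Now $\Bd\Delta$ is isotropic and $s_t$ is constant over $\Bd D^k$.

By the contact neighborhood theorem, near $\Bd\Delta$ the pair $(Y,K)$ is $(K\times\C,K\times\{0\})$, with contact form $\alpha|K+r^2d\phi$ and with $e$ along the positive real axis. Straighten $\Delta$ near its boundary so that it lies in the isotropic submanifold $\Bd\Delta\times\R$. We may then take $s_t$ constant near $\Bd D^k$.

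Apply the $h$-principle again, in $Y-K$, to the rest of $\Delta$. The covectors can be carried along, because forgetting $\vartheta$ is a fibration both on $\mathcal F$ and on $\mathcal I$. At the end $\Delta$ is isotropic, and $s_t$ is a homotopy of framings ending in one that is nowhere a positive multiple of $\alpha$.
\end{proof}

Now let $F$ be ribbon and let $W$ be a Stein ball. Choose concentric balls $B_0\subset B_1\subset\dots\subset B_r=B$ such that $B_0$ misses $F$ and each shell contains one critical point of $|z|^2$ on $F$. The pair $(B_0,\emptyset)$ is diffeomorphic to $(W,V_f)$ with $f=1$. Suppose that $(B_j,F\cap B_j)$ is diffeomorphic to some $(W,V_f)$, with orientations. The diffeomorphism carries the core of the next shell to a framed disk on $K_f$ of dimension at most $n-1$. By Lemma \ref{iso} we may suppose this disk isotropic. Lemma \ref{handle} then gives a regular $g$ with $(W,V_g)$ diffeomorphic to $(B_{j+1},F\cap B_{j+1})$. The orientations agree: those of a handle of positive index are determined by $V_f$, and the two orientations of a $0$-handle are isotopic. By induction, $F$ is some $V_f$.

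If $W$ is the unit ball, $f$ is a $C^1$-limit of the functions $f(sz)$, $s<1$, and hence of polynomials. A close enough approximation is regular and has an isotopic zero set. Together with Lemmas \ref{nec} and \ref{trade}, this completes the proof of the theorem.

\begin{theorem*}
For $n\ge4$, in any Stein ball of dimension $n$, the hypersurfaces $V_f$, the Lefschetz submanifolds and the ribbon submanifolds represent the same isotopy classes. In the unit ball of $\C^n$, polynomials $f$ suffice.
\end{theorem*}

In the examples, a knot is a homotopy $(2n-3)$-sphere embedded in $S$.

\begin{example}
Suppose $K$ has a Seifert manifold built from handles of index at most $n-1$. Push that manifold into $B$, using a corresponding Morse function as the radius. The result is ribbon, so $K$ is a $K_f$. This applies to every \emph{simple} knot, that is, every knot with an $(n-2)$-connected Seifert manifold. Every knot is concordant to a simple one \cite{L}, so every concordance class contains a $K_f$. Also, the Lefschetz conditions do not involve orientations, so the mirror image of a $K_f$ is again one.
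\end{example}

\begin{example}
Let $\pi$ be a finitely presented group with $H_1(\pi)=\mathbb Z$ and $H_2(\pi)=0$, normally generated by one element. These are Kervaire's conditions for a knot group \cite{K}, and we use a form of his construction. Attaching $3$-cells to a presentation complex gives a finite $3$-complex with group $\pi$ and the homology of a circle. Let $X$ be a smooth regular neighborhood of it in $\R^{2n}$. Attach a $2$-handle to $X$ along a normal generator. The result is contractible with simply connected boundary, so it is a ball. The cocore $F$ of the $2$-handle is a $(2n-2)$-ball with exterior $X$. By general position $(B-F,S-\Bd F)$ is $(2n-4)$-connected, so $F$ is a Lefschetz submanifold. Thus there is a polynomial $f$ for which $V_f$ is diffeomorphic to a ball and $\pi_1(B-V_f)=\pi_1(S-K_f)=\pi$.
\end{example}

\begin{example}
Let $n=2r\ge4$. The Brieskorn homology sphere $N=\Sigma(2,3,7)$ is aspherical, and its group is normally generated by one element $a$. Let $N_0$ be $N$ less an open ball. The $2n$-manifold $X=S^1\times N_0^r\times D^{r-1}$ has the homology of a circle and a spine $Q$ of dimension $n+1$. Since $\pi_1(N)$ is perfect, $\pi=\pi_1(X)$ is normally generated by $(t,a,\dots,a)$, where $t$ generates $\pi_1(S^1)$. As before, attaching a $2$-handle gives a ball. The boundary of the cocore is a slice knot $K$ with group $\pi$. By general position its complement contains a copy of $Q$.

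If $K$ were a $K_f$, then by Lemma \ref{nec} the classifying map $Q\to S^1\times N^r$ would factor through an $n$-complex. But $H^3(N;\mathbb Q)\ne0$, so by dimension shifting there is a local system $M$ of rational vector spaces with $H^2(N;M)\ne0$. This group injects into $H^2(N_0;M)$. By the K\"unneth formula, the classifying map is nonzero on cohomology of degree $n+1$ with local coefficients. So $K$ is not a $K_f$.
\end{example}

\begin{remarks}
(1) The bound $n\ge4$ is sharp. For $n=2$ every knot bounds a ribbon surface, but the figure-eight knot is not a $K_f$ \cite{R93}. For $n=3$, a standard $S^2\times D^2\subset S^5$ can be pushed into the ball as a ribbon submanifold. It is not a $V_f$, because a Stein surface contains no homologically essential sphere of self-intersection $0$ \cite{LM}.

(2) Lemma \ref{handle} holds in every Stein domain of dimension at least $2$. So for $n=3$ it still attaches handles along all isotropic framed disks. The $h$-principle is no longer available in the $3$-manifold $K_f$, and we have no characterization of the surfaces $V_f$ in that dimension.
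\end{remarks}

\end{document}
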